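\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\title{On the asymptotic structure of steady Navier--Stokes flows\\
with large thrust around a rotating three-dimensional body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Landau solution, however large, is nondegenerate in the
class of axisymmetric steady Navier--Stokes flows. In particular, no
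axisymmetric discretely self-similar flow bifurcates from the Landau family,
which answers a question studied numerically by Kwon and Tsai. We combine this
with the splitting of a flow around a rotating body into a steady and a purely
periodic part. It follows that a flow around a rotating body whose far field is
near a Landau solution of arbitrary strength converges, at an algebraic rate, to
the Landau solution determined by its thrust. We also construct such flows for
open sets of forces without symmetry and with arbitrarily large thrust.
\end{abstract}

\section{Introduction and the main results}

Let a rigid body spin about the $x_3$-axis with constant angular velocity $a\neq0$
in a viscous incompressible fluid that is at rest at infinity. Seen from the
body, the fluid fills a fixed exterior domain $\Omega\subset\R^3$, and a steady
motion obeys
\begin{equation}\label{NS}
-\Delta u-a\cR u+u\cdot\nabla u+\nabla p=f,\qquad \Div u=0,
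\end{equation}
where $\cR u:=(e_3\times x)\cdot\nabla u-e_3\times u$. Throughout, $f$ has bounded
support and solutions are smooth. Since we study the far field, we prescribe
nothing on $\partial\Omega$, not even the flux. The \emph{thrust} of the flow is
\begin{equation}\label{thrust}
b:=\int_{|x|=R}e_3\cdot\big(u\otimes u-T(u,p)\big)\frac{x}{|x|}\dd S,
\qquad T(u,p):=\nabla u+(\nabla u)^\top-pI .
\end{equation}
It does not depend on $R$ when $R$ is large.

For flows that decay like $|x|^{-1}$, convection and diffusion have the same order
at infinity, so the leading term should solve the nonlinear equation. The
candidates are the solutions of Landau \cite{La}. With $\rho:=|x|$,
$\tau:=x_3/\rho$ and $\sigma\in(-1,1)$, they are
\begin{equation}\label{landau}
U^b:=\curl\Big(\frac{2\sigma\,e_3\times x}{\rho-\sigma x_3}\Big),\qquad
P^b:=\frac{4\sigma(\tau-\sigma)}{\rho^2(1-\sigma\tau)^2}.
\end{equation}
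They satisfy $-\Delta U^b+\Div(U^b\otimes U^b)+\nabla P^b=b\,e_3\delta_0$ in $\R^3$,
where (see \cite{CK,S})
\[
b=16\pi\Big(\frac1\sigma-\frac{\operatorname{artanh}\sigma}{\sigma^2}
+\frac{4\sigma}{3(1-\sigma^2)}\Big)
=16\pi\sum_{j\ge0}\Big(\frac43-\frac1{2j+3}\Big)\sigma^{2j+1}.
\]
Thus $\sigma\mapsto b$ is an analytic diffeomorphism of $(-1,1)$ onto $\R$. For large
$|b|$, the flow $U^b$ is a strong and narrow jet.

For a body at rest, Korolev and \v Sver\'ak \cite{KS} proved that a flow with
$|u(x)|\le\varepsilon|x|^{-1}$ is asymptotic to a Landau solution if $\varepsilon$ is
small. Kang, Miura and Tsai \cite{KMT} extended this to small time-periodic
flows; see also \cite{Ao} for forces with critical decay. For \eqref{NS}, small
flows with decay $|x|^{-1}$ were constructed by Galdi \cite{G03}. Their leading term
was identified as $U^b$ by Farwig and Hishida \cite{FH} and by Farwig, Galdi and
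Kyed \cite{FGK}. In \cite{KS,KMT,FH,FGK} the terms
$U^b\cdot\nabla v+v\cdot\nabla U^b$ of the linearized equation are treated as a
perturbation of the Stokes system. These terms are scale invariant and do not
become negligible at large distance, so the method requires $|b|$ to be small.

The same asymptotic structure is expected for large flows. \v Sver\'ak \cite{S}
proved that every solution of the steady Navier--Stokes equations in
$\R^3\setminus\{0\}$ that is smooth and homogeneous of degree $-1$ is a Landau
solution. He conjectured that the bound $|u(x)|\le C|x|^{-1}$ suffices in place of
homogeneity. This is known for small $C$ \cite{KS,MT}. Kwon and Tsai \cite{KT}
examined the first way in which the conjecture could fail: axisymmetric solutions
with $u(x)=\mu u(\mu x)$ for a single $\mu>1$ might bifurcate from a large Landau
solution. They showed that swirl does not help such a bifurcation, and gave
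numerical evidence that none occurs. To our knowledge no proof has been given,
and no counterpart of the above asymptotic results is known for large $b$.

We have two goals: to exclude this bifurcation for every $b$, and to remove the
smallness of the thrust from the asymptotic theory of \eqref{NS}. The two are
linked by the idea that Hishida and Kyed \cite{HK} used for small plane flows,
following Galdi \cite{G03,G13} and Kyed \cite{Ky}. Let $Q(\theta)$ be the rotation by the
angle $\theta$ about the $x_3$-axis. In the inertial frame, a solution of \eqref{NS}
becomes the time-periodic flow $Q(at)u(Q(at)^\top x)$. Its steady and purely
periodic parts correspond to
\begin{equation}\label{split}
\overline u(x):=\frac1{2\pi}\int_0^{2\pi}Q(\theta)u\big(Q(\theta)^\top x\big)\dd\theta,
\qquad \widetilde u:=u-\overline u .
\end{equation}
We call $u$ axisymmetric if $u=\overline u$; swirl is allowed. The purely periodic
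part decays faster than $|x|^{-1}$, whatever the size of the flow. Hence the
leading term is carried by $\overline u$, and the linearization at $U^b$ has to be
understood on axisymmetric fields only.

On such fields the linearization leads to a non-self-adjoint eigenvalue problem of
fourth order. The main new step is Lemma \ref{lem:hom}. There we turn this problem
into two second-order equations, for which one energy identity excludes nonzero
imaginary eigenvalues for all $b$ at once. Our main result is the following.

\begin{thm}\label{thm:main}
For every $\beta>0$ there are $\varepsilon>0$ and $\alpha\in(0,1/2)$, depending only
on $\beta$, with the following property. Let $\{u,p\}$ solve \eqref{NS} in an
exterior domain, with $a\ne0$, and suppose that
\begin{equation}\label{near}
\limsup_{|x|\to\infty}|x|\,|u(x)-U^{b_0}(x)|\le\varepsilon
\qquad\text{for some } b_0\in[-\beta,\beta].
\end{equation}
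Then $\widetilde u(x)=O(|x|^{-2})$ and, with $b$ given by \eqref{thrust},
\begin{equation}\label{asym}
u(x)=U^b(x)+O\big(|x|^{-1-\alpha}\big)\qquad\text{as }|x|\to\infty .
\end{equation}
The same holds for $a=0$ if $u$ is axisymmetric.
\end{thm}

The case $b_0=0$ is the setting of small flows. The next result answers the
question of Kwon and Tsai. It needs no discrete self-similarity.

\begin{thm}\label{thm:isol}
For every $\beta>0$ there is $\varepsilon>0$ with the following property. Let $u$ be
a smooth axisymmetric solution of $-\Delta u+u\cdot\nabla u+\nabla p=0$, $\Div u=0$ in
$\R^3\setminus\{0\}$. If $\sup_{x\ne0}|x|\,|u(x)-U^{b_0}(x)|\le\varepsilon$ for some
$b_0\in[-\beta,\beta]$, then $u=U^b$ for some $b\in\R$.
\end{thm}

Theorem \ref{thm:main} has a consequence in which no closeness is assumed.

\begin{cor}\label{cor}
Let $\mathcal C$ be a set of velocity fields, each of which solves \eqref{NS} with
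$f=0$ in $\{|x|>R_0\}$ for some $a\neq0$ and some pressure. Suppose that the norm
$\sup_{|x|>R_0}|x||u(x)|$ is finite on $\mathcal C$ and that $\mathcal C$ is connected in
this norm. If one element of $\mathcal C$ satisfies \eqref{asym} for some $\alpha>0$,
then so does every element.
\end{cor}

So a continuous branch of scale-critical flows that starts from a small flow keeps
the Landau structure, however large it becomes.

Finally, we show that large Landau tails occur for open sets of data. Fix a smooth
radial function $\chi$ that vanishes near $0$ and equals $1$ for $|x|\ge1$, and set
\[
V^b:=\curl\Big(\chi\,\frac{2\sigma\,e_3\times x}{\rho-\sigma x_3}\Big),\qquad
f^b:=-\Delta V^b+V^b\cdot\nabla V^b+\nabla(\chi P^b).
\]
The force $f^b$ is smooth, axisymmetric and supported in $\{|x|\le1\}$.

\begin{thm}\label{thm:exist}
Let $\beta>0$ and $a\ne0$. For all but finitely many $b_0\in[-\beta,\beta]$ there is
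$\eta>0$ such that, for every $f\in C_0^\infty(\{|x|<2\})^3$ with
\[
\|\overline f-f^{b_0}\|_\infty+\big(|a|^{-1/2}+|a|^{-1}\big)\|\widetilde f\|_\infty\le\eta,
\]
system \eqref{NS} has a solution in $\R^3$ that satisfies \eqref{asym} with
$b=\int f_3\dd x$. There is $a_0=a_0(\beta)$ such that, for $|a|\ge a_0$, the
exceptional set and $\eta$ can be chosen independently of $a$.
\end{thm}

For fast rotation, therefore, the part $\widetilde f$ of the force may be large too.

We do not prove \v Sver\'ak's conjecture: axisymmetric solutions far from the
Landau family are not excluded. Nor do we treat non-axisymmetric flows around a
body at rest. The exponent $\alpha$ comes from a compactness argument and is not
explicit, whereas for small flows it can be taken close to $1$.

Section \ref{sec:landau} treats the linearization at a Landau solution, and Section
\ref{sec:stokes} the Stokes system in the rotating frame. The main results are
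proved in Section \ref{sec:proofs}.

\section{Linearization at a Landau solution}\label{sec:landau}

We write $(u\otimes v)_{ij}=u_iv_j$ and $(\Div F)_i=\partial_jF_{ij}$. In this section we
study
\begin{equation}\label{lin}
-\Delta v+\Div(U^b\otimes v+v\otimes U^b)+\nabla\pi=\Div F,\qquad\Div v=0
\end{equation}
for continuous $v$ and $F$. The first equation is tested against solenoidal fields
with compact support.

We use the interior estimate for the Stokes system that does not involve the
pressure \cite{ST}. If $v$ is solenoidal and $-\Delta v+\nabla\pi=\Div G+g$ in a ball $B$,
then for every smaller concentric ball $B'$
\begin{equation}\label{interior}
\|v\|_{C^{1/2}(B')}\le C\big(\|v\|_{L^\infty(B)}+\|G\|_{L^\infty(B)}+\|g\|_{L^\infty(B)}\big).
\end{equation}
By the usual bootstrap, solutions of \eqref{lin} with $F=0$ are smooth away from
the origin.

\subsection{Homogeneous solutions}

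In this subsection functions are complex valued, and $^*$ denotes conjugation.

\begin{lem}\label{lem:hom}
Let $b\in\R$ and $\lambda=i\xi$ with $\xi\in\R$. Let $v$ be an axisymmetric solution of
\eqref{lin} in $\R^3\setminus\{0\}$ with $F=0$, homogeneous of degree $\lambda-1$. If
$\xi\ne0$, then $v=0$. If $\xi=0$, then $v$ is a multiple of $\partial_bU^b$.
\end{lem}\begin{proof}
\emph{Step 1: reduction to ordinary differential equations.}
Let $r^2:=x_1^2+x_2^2$ and $E^2:=\partial_\rho^2+\rho^{-2}(1-\tau^2)\partial_\tau^2$. An
axisymmetric field $u=\curl(\psi r^{-2}e_3\times x)$ without swirl has vorticity
$\zeta\,e_3\times x$ with $\zeta=-r^{-2}E^2\psi$. It acts on axisymmetric functions by
\[
u\cdot\nabla=\rho^{-2}(\partial_\rho\psi\,\partial_\tau-\partial_\tau\psi\,\partial_\rho),
\]
and its steady vorticity equation is $(\Delta+2r^{-1}\partial_r)\zeta=u\cdot\nabla\zeta$.
For $U^b$ we have
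\[
\psi=\rho\Psi(\tau),\qquad\zeta=\rho^{-3}W(\tau),\qquad
\Psi=\frac{2\sigma(1-\tau^2)}{1-\sigma\tau},\qquad W=-\Psi''.
\]
Recall that a smooth axisymmetric function on the unit sphere is a smooth function
of $\tau\in[-1,1]$. All integrals in this proof are over $[-1,1]$.

Since $U^b$ has no swirl, the swirl of $v$ decouples. The function
$\Gamma:=x_1v_2-x_2v_1=\rho^\lambda G(\tau)$ satisfies $-E^2\Gamma+U^b\cdot\nabla\Gamma=0$, that is,
\[
-(1-\tau^2)G''+\Psi G'-\lambda(\lambda-1+\Psi')G=0,\qquad G(\pm1)=0.
\]
We multiply by $(1-\sigma\tau)^2G^*/(1-\tau^2)$, integrate and take the real part. This gives
\[
\int(1-\sigma\tau)^2\Big(|G'|^2+\frac{\xi^2|G|^2}{1-\tau^2}\Big)\dd\tau=0,
\]
so $G=0$.

The flux of $v$ through $\{|x|=\rho\}$ is both constant and proportional to
$\rho^{1+\lambda}$, so it is zero. Hence $v$ has a stream function
$\rho^{1+\lambda}\varphi(\tau)$ with $\varphi$ smooth and $\varphi(\pm1)=0$. Its vorticity is
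$\rho^{\lambda-3}w(\tau)\,e_3\times x$, where
\begin{equation}\label{w}
w=-\varphi''-\frac{\lambda(\lambda+1)}{1-\tau^2}\,\varphi .
\end{equation}
The linearized vorticity equation reads
\begin{equation}\label{vort}
(1-\tau^2)w''-(4\tau+\Psi)w'+(\lambda-3)(\lambda+\Psi')w=3W\varphi'+(1+\lambda)W'\varphi .
\end{equation}

If $b=0$, then $\Psi=W=0$. Testing \eqref{vort} with $(1-\tau^2)w^*$ shows that $w$ is
constant, and that $w=0$ if $\xi\ne0$. By \eqref{w}, $\varphi=0$ if $\xi\neq0$, and
$\varphi$ is a multiple of $1-\tau^2=\frac12\partial_\sigma\Psi|_{\sigma=0}$ if $\xi=0$. The case
$b<0$ follows from the case $b>0$ by the reflection $x_3\mapsto-x_3$. So let $b>0$.

\emph{Step 2: new unknowns.} Put
\[
A:=\frac1\sigma>1,\quad c:=A^2-1,\quad m:=A-\tau,\quad
K:=\frac c{m^2},\quad B:=\frac{1-\tau^2}{m^2}.
\]
Then
\begin{equation}\label{alg}
B+K=\frac{2A}m-1,\qquad \Psi=2mB,\qquad\Psi'=2-2K,\qquad W=\frac{4c}{m^3}.
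\end{equation}
The operator
\[
\cA y:=-(1-\tau^2)y''+4\tau y'-\frac{4(1-\tau^2)}m\,y'
=-\frac{m^4}{1-\tau^2}\Big(\frac{(1-\tau^2)^2}{m^4}\,y'\Big)'
\]
is symmetric and nonnegative on $C^\infty[-1,1]$ for the measure $Bm^{-2}\dd\tau$.
Let $\mathcal M w$ denote the left-hand side of \eqref{vort}. Using \eqref{alg} and
$\tau/m=A/m-1$, direct differentiation gives, for every smooth $y$,
\begin{align}
-m^2(By)''&=\Big(\cA+6K-\frac{4A}m\Big)y,\label{id1}\\
-m^3\mathcal M(y/m^3)&=\big(\cA+2\lambda K-\lambda(\lambda-1)\big)y,\label{id2}\\
m\,\cA(y/m)&=\cA y-\frac{2(1-\tau^2)}m\,y'-\Big(6B-\frac{4\tau}m\Big)y.\label{id3}
\end{align}
We define smooth functions $y,q,d$ on $[-1,1]$ by
\begin{equation}\label{def}
\varphi=By,\qquad q:=m\big(\cA-\lambda(\lambda+1)\big)y-4Ay,\qquad d:=q+4A(1+\lambda)y .
\end{equation}
By \eqref{w} and \eqref{id1}, $m^3w=q+6cy/m$. Moreover,
\[
m^3\big(3W\varphi'+(1+\lambda)W'\varphi\big)
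=\frac{6c}m\Big[\frac{2(1-\tau^2)}m\,y'+\Big(6B-\frac{4\tau}m+2\lambda B\Big)y\Big].
\]
We insert this into \eqref{vort} and use \eqref{id2} and \eqref{id3}. The terms with
$y'$ cancel, and we obtain
\[
-\big(\cA+2\lambda K-\lambda(\lambda-1)\big)q
=\frac{6c}m\Big[\cA y+\big(2\lambda(B+K)-\lambda(\lambda-1)\big)y\Big].
\]
By \eqref{alg}, the bracket equals $(\cA-\lambda(\lambda+1))y+4A\lambda y/m=d/m$. Therefore
\begin{equation}\label{eq:q}
\big(\cA+2\lambda K-\lambda(\lambda-1)\big)q=-6Kd .
\end{equation}
From \eqref{eq:q} and \eqref{def} we find
\begin{align*}
\big(\cA-\lambda(\lambda+1)\big)q&=-6Kd-2\lambda(K+1)q,\\
4A(1+\lambda)\big(\cA-\lambda(\lambda+1)\big)y&=\frac{4A}m(1+\lambda)(q+4Ay)=\frac{4A}m(\lambda q+d).
\end{align*}
Adding these and using \eqref{alg} gives
$(\cA+6K-4A/m-\lambda(\lambda+1))d=2\lambda Bq$. In terms of $D:=Bd$ and $Z:=\lambda q$, and
by \eqref{id1}, this is
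\begin{equation}\label{eq:D}
-D''-\frac{\lambda(\lambda+1)}{1-\tau^2}\,D=\frac{2BZ}{m^2},\qquad D(\pm1)=0 .
\end{equation}

\emph{Step 3: the energy identity.} Since $\lambda=i\xi$, equation \eqref{eq:q} reads
\[
(\cA+\xi^2)q+(1+2K)Z=-6Kd .
\]
We multiply by $Z^*Bm^{-2}$ and integrate. The first term is then purely
imaginary, so
\begin{equation}\label{en1}
\int\Big[(1+2K)B|Z|^2+6K\re(DZ^*)\Big]\frac{\dd\tau}{m^2}=0 .
\end{equation}
Next we set
\[
A_1:=1+\frac{A-1}3,\qquad M:=A_1-\tau,\qquad
\nu:=2-\frac{1-\tau^2}M=\frac{2(A_1-1)+(1-\tau)^2}M>0 .
\]
We multiply \eqref{eq:D} by $cD^*/(2M)$, integrate and take the real part. Since
$-\re\lambda(\lambda+1)=\xi^2\ge0$ and $cB/M=K(2-\nu)$, we get
\[
\frac c2\int\Big(\frac{|D'|^2}M-\frac{|D|^2}{M^3}\Big)\dd\tau
\le\int K(2-\nu)\re(DZ^*)\frac{\dd\tau}{m^2}.
\]
By \eqref{en1} and completion of the square, the right-hand side equals
\[
-\int\Big[\frac{(1+2K)B}3|Z|^2+K\nu\re(DZ^*)\Big]\frac{\dd\tau}{m^2}
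\le\frac34\int\frac{c^2\nu^2}{m^2(m^2+2c)}\,\frac{|D|^2}{1-\tau^2}\dd\tau .
\]
To bound the left-hand side from below, write $D=(1-\tau^2)\vartheta$. Since
$(2\tau/M)'=2A_1/M^2$, integration by parts gives
\[
\int\frac{|D'|^2}M\dd\tau=\int\frac{(1-\tau^2)^2|\vartheta'|^2}M\dd\tau
+\int\frac{2A_1}{M^2}\,\frac{|D|^2}{1-\tau^2}\dd\tau .
\]
As $2A_1-(1-\tau^2)/M\ge\nu$, the last three displays yield
\begin{equation}\label{en2}
\int\frac{\nu}{M^2}\Big(1-\frac{3c\nu M^2}{2m^2(m^2+2c)}\Big)\frac{|D|^2}{1-\tau^2}\dd\tau\le0 .
\end{equation}

We claim that the factor in parentheses is positive. Since $0\le1-\tau\le2$, we have
$m\ge\frac12(A+1)(1-\tau)\ge\sqrt A\,(1-\tau)$. Hence $(1-\tau)^2\le m^2/\sqrt c$.
Together with $A-1\le m$ and $M\le m$, this gives
\begin{align*}
\tfrac32c\nu M^2&=cM\Big(A-1+\tfrac32(1-\tau)^2\Big)
\le m^2\Big(c+\tfrac32\sqrt c\,m\Big)\\
&\le m^2\Big(c+\tfrac34(m^2+c)\Big)<m^2(m^2+2c),
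\end{align*}
as claimed. Thus $d=0$ by \eqref{en2}, and $Z=0$ by \eqref{en1}.

If $\xi\ne0$, then $q=0$, and $y=0$ by \eqref{def}. If $\xi=0$, then $\cA q=0$ by
\eqref{eq:q}, so $q$ is constant, and so is $y=-q/(4A)$. In this case $\varphi$ is a
multiple of $B=-\frac12\partial_A\Psi$, which completes the proof.
\end{proof}

We indicate where \eqref{def} comes from. Put $h=\psi/r^2$ and $g=1/h$. For a Landau
solution, $\zeta/h^3$ and $2(|\nabla g|^2+\partial_3g)$ are the same constant. Up to a
common factor, $q$ is the variation of the first expression and $d$ is the
variation of their difference. For Stokes flow, $h$ is biharmonic as a function on
$\R^5$. The choice of $d$ was suggested by the scalar curvature quantity that
Gursky and Malchiodi \cite{GM} use for fourth-order equations.

\subsection{Scale-critical solutions}

We pass from homogeneous to arbitrary solutions by spectral localization in the
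variable $\log|x|$, in the manner of Beurling's theorem on bounded functions.

\begin{lem}\label{lem:liou}
Let $v$ be an axisymmetric solution of \eqref{lin} in $\R^3\setminus\{0\}$ with $F=0$ and
$\sup|x||v(x)|<\infty$. Then $v$ is a multiple of $\partial_bU^b$.
\end{lem}

\begin{proof}
Set $Y(s,\omega):=e^sv(e^s\omega)$ for $s\in\R$ and $|\omega|=1$. Since \eqref{lin} is linear
and scale invariant, translation in $s$ and convolution in $s$ with an integrable
function preserve the class of solutions under consideration.

Let $\xi\ne0$. Take a Schwartz function $\kappa$ whose Fourier transform equals $1$
on $[-1,1]$ and vanishes outside $[-2,2]$. For $\eta>0$ put
$\kappa_\eta(s):=\eta\kappa(\eta s)e^{i\xi s}$ and $Y_\eta:=\kappa_\eta*Y$. Then
$Y_\eta=\kappa_{2\eta}*Y_\eta$, so
\[
\|(\partial_s-i\xi)Y_\eta\|_\infty\le C\eta\|Y_\eta\|_\infty .
\]
Suppose that $Y_\eta\ne0$ along a sequence $\eta\to0$. We normalize $Y_\eta$ to have
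supremum $1$ and translate it so that $\sup_\omega|Y_\eta(0,\omega)|\ge1/2$. By
\eqref{interior}, a subsequence converges locally uniformly. The limit is a nonzero
solution that is homogeneous of degree $i\xi-1$, contrary to Lemma \ref{lem:hom}.

Thus $Y_\eta=0$ for small $\eta$, and the Fourier transform of $Y(\cdot,\omega)$ vanishes
near $\xi$. As $\xi\neq0$ was arbitrary, $Y(\cdot,\omega)$ is a bounded polynomial and
hence constant. Lemma \ref{lem:hom} with $\xi=0$ now applies.
\end{proof}

The remaining solution $\partial_bU^b$ is detected by the thrust. Fix a smooth radial
function $\chi_0$ with $\chi_0=1$ for $|x|\le5/4$ and $\chi_0=0$ for $|x|\ge7/4$. Put
$\phi:=\frac12\curl(\chi_0\,e_3\times x)$ and $\phi_R(x):=\phi(x/R)$. The field $\phi_R$ is
solenoidal and axisymmetric, and equals $e_3$ for $|x|\le 5R/4$. Define
\begin{align*}
\mathfrak b_R(u)&:=-\int\big(u\cdot\Delta\phi_R+u\otimes u:\nabla\phi_R\big)\dd x,\\
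\ell_R(v,F)&:=-\int\big(v\cdot\Delta\phi_R+(U^b\otimes v+v\otimes U^b-F):\nabla\phi_R\big)\dd x .
\end{align*}
Both integrands are supported in $\{R<|x|<2R\}$. The equation for $U^b$ gives
$\mathfrak b_R(U^b)=b$, and differentiation in $b$ gives
\begin{equation}\label{detect}
\ell_R(\partial_bU^b,0)=1 .
\end{equation}

The next lemma is a three-annulus estimate of the kind used by Simon \cite{Si}.

\begin{lem}\label{lem:three}
For every $\beta>0$ there are $L\ge2$ and $C_0>0$ with the following property. Let
$|b|\le\beta$ and $R>0$. Let $v$ be a bounded axisymmetric solution of \eqref{lin} in
$S_R:=\{e^{-L}R<|x|<e^LR\}$ with $\ell_R(v,F)=0$. Then
\begin{equation}\label{three}
\sup_{|x|=R}|x||v(x)|\le\frac14\sup_{S_R}|x||v(x)|+C_0\sup_{S_R}|x|^2|F(x)| .
\end{equation}
\end{lem}

\begin{proof}
By scaling we may take $R=1$. If the assertion fails, there are counterexamples
$(b_j,v_j,F_j)$ with $L=C_0=j$. We normalize them by $\sup_{|x|=1}|v_j|=1$. Then
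$|x||v_j|\le4$ and $|x|^2|F_j|\le1/j$ on $\{e^{-j}<|x|<e^j\}$. By \eqref{interior}, along a
subsequence $b_j\to b$ and $v_j\to v$ locally uniformly in $\R^3\setminus\{0\}$. The
limit satisfies the hypotheses of Lemma \ref{lem:liou}, as well as $\ell_1(v,0)=0$.
By \eqref{detect}, $v=0$. This contradicts $\sup_{|x|=1}|v|=1$.
\end{proof}

\section{Stokes system in the rotating frame}\label{sec:stokes}

For $\gamma>0$, let $X_\gamma$ be the space of continuous fields on $\R^3$ with
\[
\|g\|_\gamma:=\sup_{x\in\R^3}(1+|x|)^\gamma|g(x)|<\infty .
\]
The splitting \eqref{split} extends to scalars, and to tensors by averaging
$Q(\theta)G(Q(\theta)^\top x)Q(\theta)^\top$. It commutes with $\Delta$, $\nabla$, $\Div$ and $\cR$,
and we have $\cR\overline u=\overline{\cR u}=0$. We consider
\begin{equation}\label{rot}
-\Delta z-a\cR z+\nabla\pi=\Div G,\qquad\Div z=0\qquad\text{in }\R^3 .
\end{equation}
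The following lemma is a three-dimensional form of the estimates in \cite{HK}; see
\cite{Ky} for the decay of the purely periodic fundamental solution. We include a
short proof.

\begin{lem}\label{lem:rot}
Let $a\ne0$, $\gamma\in(1,3)$ and $G\in X_\gamma$. Then \eqref{rot} has exactly one continuous
solution $z=\cS_aG$ that tends to zero at infinity. The operator $\cS_a$ commutes
with the splitting, $\cS_a\overline G$ does not depend on $a$, and
\begin{equation}\label{rotest}
\|\cS_a\overline G\|_{\gamma-1}\le C\|\overline G\|_\gamma,\qquad
\|\cS_a\widetilde G\|_\gamma\le C\big(|a|^{-1/2}+|a|^{-1}\big)\|\widetilde G\|_\gamma ,
\end{equation}
where $C$ depends only on $\gamma$.
\end{lem}

\begin{proof}
Put $\cT:=2\pi/|a|$ and $H(t,x):=Q(at)G(Q(at)^\top x)Q(at)^\top$. Then $z$ solves
\eqref{rot} if and only if $w(t,x):=Q(at)z(Q(at)^\top x)$ solves the nonstationary
Stokes system on $\R\times\R^3$ with right-hand side $\Div H$.

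Suppose first that $G=0$ and that $z$ tends to zero at infinity. Every spatial
mollification of $\curl w$ is a bounded entire solution of the heat equation that
tends to zero as $|x|\to\infty$, so it vanishes. Hence $w$ is harmonic, and $w=0$.
This proves uniqueness.

Let $\cK(s,x)$ be the kernel of $e^{s\Delta}\mathbb P\Div$, where $\mathbb P$ is the Helmholtz
projection. We recall from \cite{So} that
\[
|\cK(s,x)|\le C(|x|^2+s)^{-2},\qquad|\partial_s\cK(s,x)|\le C(|x|^2+s)^{-3}.
\]
In particular $\int_0^\infty|\cK|\dd s\le C|x|^{-2}$. Since $1<\gamma<3$, the integral
\[
w(t):=\int_0^\infty\cK(s)*H(t-s)\dd s
\]
converges absolutely, and $\|w(t)\|_{\gamma-1}\le C\|G\|_\gamma$. It solves the
nonstationary system. Because $\cK$ is equivariant under rotations, $w$ has the
above form with $z=w(0)$, and $\cS_a$ commutes with the splitting. If $G=\overline G$,
then $H=G$, so $z$ does not depend on $a$.

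Now let $\overline G=0$. Then $H_1(t):=\int_0^tH(t')\dd t'$ is $\cT$-periodic, vanishes at
$t=-\cT$, and satisfies $\|H_1(t)\|_\gamma\le C\cT\|G\|_\gamma$. Integration by parts gives
\[
z=\int_0^\cT\cK(s)*H(-s)\dd s+\int_\cT^\infty\partial_s\cK(s)*H_1(-s)\dd s .
\]
Therefore
\[
|z(x)|\le C\|G\|_\gamma\int k(x-y)(1+|y|)^{-\gamma}\dd y,\qquad
k(x):=\frac{\cT}{|x|^2(|x|^2+\cT)} .
\]
We have $\|k\|_{L^1}=C\cT^{1/2}$, which settles the case $|x|\le1$. For $|x|>1$, the
region $|y|\ge|x|/2$ contributes at most $C\cT^{1/2}|x|^{-\gamma}$ to the integral, and the
region $|y|<|x|/2$ at most $C\cT|x|^{-4}|x|^{3-\gamma}$. This proves \eqref{rotest}.
\end{proof}

Since $\cR z=\Div(z\otimes(e_3\times x))-e_3\times z$, estimate \eqref{interior} shows that
$\cS_a$ maps bounded subsets of $X_\gamma$ to locally equicontinuous families.

To treat forces that are not in divergence form, we put
\[
(\mathcal Nh)_{ij}:=\partial_j\Big(\frac{-1}{4\pi|x|}\Big)*h_i\qquad\text{for }h\in C_0^\infty(\R^3)^3 .
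\]
Then $\Div\mathcal Nh=h$, and $\mathcal N$ commutes with the splitting. Moreover,
$\|\mathcal Nh\|_2\le C\|h\|_\infty$, and $\|\mathcal Nh\|_3\le C\|h\|_\infty$ if $\int h\dd x=0$. Here
$\|\cdot\|_2$ and $\|\cdot\|_3$ are the norms of $X_2$ and $X_3$, and $C$ depends only on the
support of $h$.

\section{Proofs of the main results}\label{sec:proofs}

Given $\beta$, let $L$ and $C_0$ be the constants of Lemma \ref{lem:three} for $\beta+1$,
and put $\alpha:=(\log2)/L$, so that $\alpha<1/2$ and $e^{\alpha L}=2$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $R_0$ so large that $\{|x|\ge R_0\}$ lies in $\Omega$ and is disjoint from the
support of $f$. By \eqref{near}, $u(x)=O(|x|^{-1})$.

\emph{The purely periodic part.} For $|x|>R_0$ we have
\[
-\Delta\widetilde u-a\cR\widetilde u+\nabla\widetilde p=-\Div\widetilde{(u\otimes u)},
\qquad\Div\widetilde u=0 ,
\]
and $\widetilde u$ has zero flux through spheres centred at the origin. Let $\chi_1$ be a
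smooth radial function that vanishes for $|x|\le2R_0$ and equals $1$ for $|x|\ge3R_0$.
The function $\nabla\chi_1\cdot\widetilde u$ has integral zero. By Bogovski\u\i's theorem, it
is the divergence of some $z_0\in C_0^\infty(\{R_0<|x|<4R_0\})^3$. Its rotational
average vanishes, so we may replace $z_0$ by $\widetilde z_0$.

The field $z:=\chi_1\widetilde u-z_0$, with pressure $\chi_1\widetilde p$, solves \eqref{rot} with
\[
G=-\chi_1\widetilde{(u\otimes u)}+\mathcal Nh
\]
for some $h\in C_0^\infty(\R^3)^3$ with $\overline h=0$. Thus $G\in X_2$ and $\overline G=0$.
Lemma \ref{lem:rot} gives $z\in X_2$, that is, $\widetilde u(x)=O(|x|^{-2})$. If $a=0$ and
$u$ is axisymmetric, this step is not needed.

\emph{The thrust.} We multiply \eqref{NS} by $\phi_R$ and integrate over $\{|x|>R\}$,
where $R>R_0$. The term $\cR u$ drops out, because $\phi_R$ is axisymmetric and
$\overline{\cR u}=0$. We obtain $b=\mathfrak b_R(u)$. Testing with $\phi_R-\phi_{R'}$ shows in
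the same way that this number is independent of $R$.

Let $R\to\infty$ in $b-b_0=\mathfrak b_R(u)-\mathfrak b_R(U^{b_0})$. For $\varepsilon\le1$,
\eqref{near} gives $|b-b_0|\le C\varepsilon$ with $C=C(\beta)$. So $|b|\le\beta+1$ if
$\varepsilon$ is small. The map $b\mapsto|x|U^b$ is locally Lipschitz in the supremum
norm, and averaging does not increase this norm. Hence
\[
v:=\overline u-U^b,\qquad N(R):=\sup_{|x|\ge R}|x||v(x)|
\]
satisfy $N(R)\le C_1\varepsilon$ for all large $R$, with $C_1=C_1(\beta)$.

\emph{The steady part.} We average \eqref{NS} and use
$\overline{u\otimes u}=\overline u\otimes\overline u+\overline{\widetilde u\otimes\widetilde u}$. It
follows that $v$ solves \eqref{lin} for $|x|>R_0$, with
\[
F=-v\otimes v-\overline{\widetilde u\otimes\widetilde u},\qquad
\ell_R(v,F)=\mathfrak b_R(u)-\mathfrak b_R(U^b)=0 .
\]
We take $\varepsilon$ so small that $C_0C_1\varepsilon\le1/12$, and apply Lemma
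\ref{lem:three} on every sphere of radius at least $e^LR$. For large $R$ this gives
\[
N(e^LR)\le\tfrac14N(R)+C_0N(R)^2+C_2R^{-2}\le\tfrac13N(R)+C_2R^{-2},
\]
where $C_2$ may depend on $u$. Consequently
\[
(e^LR)^\alpha N(e^LR)\le\tfrac23R^\alpha N(R)+2C_2R^{\alpha-2}.
\]
By iteration and the monotonicity of $N$, the quantity $R^\alpha N(R)$ is bounded as
$R\to\infty$. Together with the decay of $\widetilde u$, this is \eqref{asym}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isol}]
As above, $b:=\mathfrak b_R(u)$ does not depend on $R\in(0,\infty)$, and
$|b-b_0|\le C\varepsilon$. The field $v:=u-U^b$ satisfies
$N:=\sup_{x\ne0}|x||v(x)|\le C_1\varepsilon$. It solves \eqref{lin} in $\R^3\setminus\{0\}$ with
$F=-v\otimes v$, and $\ell_R(v,F)=0$ for all $R$. Lemma \ref{lem:three} on all spheres
gives $N\le N/4+C_0N^2\le N/3$ for small $\varepsilon$. Hence $N=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
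Let $\mathcal C_0$ be the set of elements of $\mathcal C$ that satisfy \eqref{asym} for some
$\alpha>0$. Fix $u\in\mathcal C$. The thrust $\mathfrak b_R$ is bounded by some $\beta$ on the
unit ball about $u$. Let $\delta:=\frac12\min\{1,\varepsilon(\beta)\}$. If one element of
$\mathcal C$ within distance $\delta$ of $u$ belongs to $\mathcal C_0$, then all such elements
satisfy \eqref{near}, and so belong to $\mathcal C_0$ by Theorem \ref{thm:main}. Thus
$\mathcal C_0$ is open and closed in $\mathcal C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $X:=X_{1+\alpha}$, and let $|b|\le\beta+1$. By Lemma \ref{lem:rot} with $\gamma=2+\alpha$,
\[
\cL_bz:=z+\cS_a(V^b\otimes z+z\otimes V^b)
\]
is a bounded operator on $X$. It depends analytically on $b$, and $\cL_0=I$. Since
$V^b$ is axisymmetric, $\cL_b$ preserves the decomposition
$X=\overline X\oplus\widetilde X$ given by \eqref{split}.

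On $\widetilde X$, the operator $\cL_b-I$ maps bounded sets to locally equicontinuous
bounded subsets of $X_{2+\alpha}$. It is therefore compact, and $\cL_b$ is a Fredholm
operator of index zero on $\widetilde X$.

On $\overline X$, the operator $\cL_b$ does not depend on $a$. Let $z\in\overline X$, and put
$g:=\cL_bz$ and $v:=z-g$. Then $v$ is solenoidal and axisymmetric, and
\[
-\Delta v+\nabla\pi=-\Div(V^b\otimes z+z\otimes V^b)\qquad\text{in }\R^3 .
\]
For $|x|>1$ this is \eqref{lin} with $F=-(U^b\otimes g+g\otimes U^b)$. Testing with $\phi_R$
gives $\ell_R(v,F)=0$ for $R>1$. We multiply \eqref{three} by $R^\alpha$ and use
$R^\alpha\le2|x|^\alpha$ on $S_R$. This yields
\[
\sup_{|x|\ge e^L}|x|^{1+\alpha}|v(x)|\le\frac12\sup_{|x|\ge1}|x|^{1+\alpha}|v(x)|+C\|g\|_X .
\]
The supremum on the right is finite, so we conclude that
\[
\|z\|_X\le C\|\cL_bz\|_X+C\sup_{|x|\le e^L}|(\cL_b-I)z| .
\]
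By equicontinuity, the last term is the norm of the image of $z$ under a compact
operator. Hence $\cL_b$ has finite-dimensional kernel and closed range on
$\overline X$. The index of such operators is locally constant
\cite[Theorem IV.5.17]{Ka}, and $\cL_0=I$, so the index is zero.

An analytic family of Fredholm operators of index zero on an interval, which is
invertible at one point, is invertible outside a discrete set
\cite[Section XI.8]{GGK}. Thus $\cL_{b_0}$ is invertible on $X$ for all but finitely
many $b_0\in[-\beta,\beta]$. Fix such a $b_0$. Then $\cL_b^{-1}$ exists and is uniformly
bounded for $b$ near $b_0$.

Testing the definition of $f^b$ with $\phi_R$ gives $\int f^b\dd x=be_3$. Given $f$ as in
the theorem, put $b:=\int f_3\dd x$ and $G:=\mathcal N(f-f^b)$. Then
\[
|b-b_0|\le C\eta,\qquad\|\overline f-f^b\|_\infty\le C\eta,\qquad\int(\overline f-f^b)\dd x=0 .
\]
So $\|\overline G\|_3\le C\eta$ and $\|\widetilde G\|_2\le C\|\widetilde f\|_\infty$. Lemma
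\ref{lem:rot} gives $\|\cS_aG\|_X\le C\eta$.

Since $\cR V^b=0$, the field $u=V^b+z$ solves \eqref{NS} provided that
\[
z=\cL_b^{-1}\big(\cS_aG-\cS_a(z\otimes z)\big).
\]
Note that such a $z$ lies in the range of $\cS_a$ and is therefore solenoidal. The
bilinear map $(z,z')\mapsto\cS_a(z\otimes z')$ is bounded on $X$. For small $\eta$, the
contraction principle thus provides a solution $z\in X$. By interior regularity
$u$ is smooth, and it satisfies \eqref{asym}.

Finally, \eqref{rotest} shows that $\|\cL_b-I\|\le1/2$ on $\widetilde X$ for all
$|b|\le\beta+1$ if $|a|\ge a_0(\beta)$ with $a_0(\beta)$ large. For such $a$, the
invertibility of $\cL_b$ is decided on $\overline X$, and all constants above are
independent of $a$.
\end{proof}

\end{document}
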